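\documentclass[11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\lk}{link}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness of multisections in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rubinstein and Tillmann divided every closed piecewise linear manifold into $1$--handlebodies whose intersections have low-dimensional spines. Courte, Moussard, Ren and Zhou recently showed that a closed $n$--manifold can be divided into $n-1$ pieces so that all intersections are $1$--handlebodies, apart from a central surface. We prove that any two decompositions of the latter kind become isotopic after stabilisation, in both the piecewise linear and the smooth category. This extends the theorems of Reidemeister--Singer and Gay--Kirby to all dimensions. More generally, we determine which monotone bounds on the spines give stable uniqueness.
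\end{abstract}

\maketitle

\section{Introduction}

Heegaard splittings of $3$--manifolds and trisections of $4$--manifolds each rest on two theorems: they exist, and any two of the same manifold become isotopic after stabilisation \cite{Re,Si,GK}. Rubinstein and Tillmann \cite{RT} proved an existence theorem in all dimensions, using $\lfloor n/2\rfloor+1$ handlebodies in dimension $n$, and asked when two of their multisections have a common stabilisation. Ben Aribi, Courte, Golla and Moussard proposed a notion with $n-1$ pieces, in which all intersections are $1$--handlebodies except for a central surface. They asked whether such multisections exist and whether they are stably unique \cite[Questions 1.2 and 1.3]{BCGM}. Courte, Moussard, Ren and Zhou \cite{CMRZ} proved existence. To our knowledge, uniqueness was not known in any dimension above four. This paper proves it.

\begin{theorem}\label{thm:main}
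Let $M$ be a closed, connected, piecewise linear or smooth manifold of dimension $n\ge3$. Any two multisections of $M$ with central surface become isotopic after finitely many stabilisations.
\end{theorem}

The stabilisations are those of \cite{BCGM}, namely connected sums with the genus one multisections of $S^n$. We do not assume that $M$ is orientable.

We work with a definition that covers both kinds of multisection. Manifolds and maps are piecewise linear (PL) unless they are called smooth. Fix a set $S$ of $k\ge2$ \emph{colours} and put $m=n-k+1$. A subset of $S$ is \emph{proper} if it is neither empty nor all of $S$. For $I\subseteq S$ let $E^I=\{y\in\R^I:\sum y_i=0\}$, and give $y\in E^I$ the colour $i$ if $y_i$ is a largest coordinate.

\begin{definition}[Filling]\label{def:filling}
A \emph{filling} $X$ of a compact $n$--manifold $W$ is a cover by compact sets $X_i$, $i\in S$, such that a point whose set of colours is $I$ has a colour-preserving chart to $\R^{n-|I|+1}\times E^I$. At boundary points the first factor is a half-space. The \emph{strata} are the sets $X_I=\bigcap_{i\in I}X_i$, and the $m$--manifold $X_S$ is the \emph{centre}.
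\end{definition}

\begin{definition}[Multisection]
A \emph{profile} assigns an integer $1\le d_I\le m-1$ to each proper $I\subset S$, so that $d_I\le d_J$ for $I\subset J$, and
\begin{equation}\label{eq:P}
d_{A_1}+\dots+d_{A_s}\ge m
\end{equation}
for every partition of $S$ into $s\ge2$ non-empty parts $A_j$. The profile is \emph{exact} if equality holds for all partitions with $s=2$ and for no others. A \emph{$d$--multisection} of a closed $n$--manifold is a filling in which $X_I$ has a spine of dimension at most $d_I$ for each proper $I$.
\end{definition}

The bound $d_I\le m-1$ says that the spines have codimension at least two, as in the generalised multisections of \cite{RT}. The inequalities \eqref{eq:P} are the cup product obstructions to existence found in \cite{CMRZ}; see also \cite{Sa}.

\medskip
\textbf{Examples.}
Multisections with central surface have $k=n-1$, $m=2$ and $d\equiv1$. This profile is exact, and so is every constant profile $d\equiv m/2$. For instance, one may divide a $6$--manifold into three pieces with $d\equiv2$. The multisections constructed in \cite{RT} have $k=\lfloor n/2\rfloor+1$ and $d_I=\min(|I|,m-1)$. This profile is exact only for $n=3,4$.

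\medskip
\textbf{Stabilisation.}
Let $B(A,p)$ be the product of a $p$--disc with a simplex centred at the origin of $E^A$, coloured by the second factor. Suppose $S=A\sqcup C$ and $p+q=m$, with $p\le d_A$ and $q\le d_C$. Colour the two parts of
\begin{equation}\label{eq:sphere}
S^n=\bigl(\partial B(A,p+1)\times B(C,q+1)\bigr)\cup\bigl(B(A,p+1)\times\partial B(C,q+1)\bigr)
\end{equation}
by their first and second factor respectively. This is a $d$--multisection with centre $S^p\times S^q$. A \emph{stabilisation} is a connected sum with one of these spheres, taken along a copy of $B(S,m)$. For $d\equiv1$ these are the stabilisations of \cite{BCGM}. Those of \cite{RT} have $|A|=p=1$.

Theorem~\ref{thm:main} is a special case of the following result.

\begin{theorem}\label{thm:general}
Let $d$ be a profile. The following hold in the PL and in the smooth category.
\begin{enumerate}
\item Every closed, connected $n$--manifold has a $d$--multisection.
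\item If $d$ is exact, then any two $d$--multisections of a closed, connected $n$--manifold have a common stabilisation up to isotopy.
\item If $d$ is not exact, then the $n$--torus has two $d$--multisections without a common stabilisation.
\end{enumerate}
\end{theorem}

\textbf{Existence (\S\ref{sec:existence}).}
When $d_I$ depends only on $|I|$, the PL case of (1) and its relative version are due to Sadykov \cite{Sa}. Our induction merges colours and so needs general profiles. We include a short proof, which uses a form of the handle trading of \cite{Sin,CMRZ,Sa}.

\medskip
\textbf{Uniqueness (\S\ref{sec:uniqueness}).}
To prove (2), we first connect two multisections by bistellar flips of coloured triangulations. We then forbid more and more kinds of flip until none are left. The first step imposes the bounds on the top-dimensional pieces. It builds on the method of Izmestiev, Klee and Novik \cite{IKN}, and it is here that the strict inequalities are used. To impose the bound on a further stratum $X_I$, we fill $X_I$ itself, treating $I$ as a single colour, and hand the parts of the other colours to the neighbouring pieces. By induction on $k$, this operation is well defined modulo the flips that remain allowed. It also absorbs the flips that have just been forbidden. Stabilisations enter only when two colours are left.

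\medskip
\textbf{Diagrams.}
By \cite[Theorem 3.2]{BCGM}, an abstract multisection diagram determines a unique multisected PL manifold. A multisection determines its diagram up to homeomorphism and handleslides. Existence and Theorem~\ref{thm:main} therefore give:

\begin{corollary}
For $n\ge3$, closed, connected, orientable PL $n$--manifolds up to homeomorphism correspond bijectively to $(n-1)$--section diagrams up to homeomorphism, handleslides and connected sum with genus one diagrams of $S^n$.
\end{corollary}

\textbf{Non-uniqueness (\S\ref{sec:non}).}
Lambert-Cole and Miller \cite{LM} observed that $S^5$ has two trisections without a common stabilisation. We show that for the profile of \cite{RT}, every closed, connected manifold of dimension at least five has infinitely many stable classes. Our results leave the following open; compare the question in \cite{LM}.

\begin{question}
If $d$ is not exact, are any two $d$--multisections related, through $d$--multisections, by a finite list of local moves?
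\end{question}

\textbf{Smooth manifolds (\S\ref{sec:smooth}).}
The smooth statements are deduced from the PL ones by parametrised smoothing theory, which is used nowhere else.

\section{Existence of multisections}\label{sec:existence}

We refer to \cite{RS} for PL topology. Since a filling is locally a product, the existence and uniqueness theorems for collars and regular neighbourhoods hold compatibly with all strata, and relative to choices made in the boundary; compare \cite[II.4]{BRS}. Collars and regular neighbourhoods are always meant in this sense. The frontier of a codimension zero submanifold is always assumed to have such a bicollar.

Homeomorphisms of filled manifolds preserve colours. Two fillings of $W$ are \emph{isotopic} if they are related by an ambient isotopy that preserves the filling of $\partial W$ at all times. Using a collar, one can make this isotopy fix $\partial W$ pointwise. By the Alexander trick, replacing a filled ball in $W$ by another with the same boundary is well defined up to isotopy.

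\subsection{Fillings and coloured triangulations}\label{sec:triang}

Write $\partial_0X_I=X_I\cap\partial W$. A non-empty stratum $X_I$ is a manifold of dimension $n-|I|+1$, whose boundary is the union of $\partial_0X_I$ and the $X_{I\cup j}$ with $j\notin I$. Conversely, coning in links shows that a cover with these properties, in $W$ and in $\partial W$, is a filling. In particular, merging two colours of a filling gives a filling.

For proper $I$, call $X_I$ \emph{good} if it is obtained from a collar on $\partial_0X_I$ by attaching handles of index at most $d_I$. Equivalently, it collapses to the union of $\partial_0X_I$ and a polyhedron of dimension at most $d_I$. A filling is \emph{good} if all its proper strata are.

A filling of a ball with colour set $A$ is \emph{standard} if every $X_I$ with $I\subseteq A$, and every $\partial_0X_I$ with $I\subsetneq A$, is a ball. Coning stratum by stratum shows that it is homeomorphic to $B(A,p)$, where $p=\dim X_A$. It also shows that two standard fillings with the same boundary are isotopic. Merging colours preserves standardness. We put $\Sigma(A,p)=\partial B(A,p+1)$.

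Let $K$ be a triangulation of $W$ with arbitrarily coloured vertices, and let $K_i$ be the full subcomplex on the vertices of colour $i$. The \emph{dual filling} $X(K)$ has as its $i$th piece the union of the dual cells of these vertices, which is the derived neighbourhood of $K_i$. If a simplex $\sigma$ has $|\sigma|$ vertices and colour set $I$, its \emph{excess} is $e(\sigma)=|\sigma|-|I|$. Write $\sigma_i$ for its face of colour $i$.

The stratum $X(K)_I$ is the order complex of the simplices whose colour set contains $I$. Discarding the vertices of other colours is a closure operator on this poset. Hence $X(K)_I$ collapses to the order complex of the simplices with colour set exactly $I$ \cite{Ko}. This is a cell complex with one cell $\prod_{i\in I}\sigma_i$, of dimension $e(\sigma)$, for each such simplex; it is the spine used in \cite{RT}. In particular, a simplex $\alpha$ with colour set $A$ is a standard ball $B(A,e(\alpha))$.

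For filled balls or spheres $P$ and $Q$, define the \emph{join}
\begin{equation}\label{eq:join}
P*Q=(P\times cQ)\cup_{P\times Q}(cP\times Q),
\end{equation}
where $c$ denotes the cone, the first part is coloured by $P$, and the second by $Q$. The order complex of a product of posets triangulates the product of their order complexes. So the dual filling of a simplicial join is the join of the dual fillings. The sphere \eqref{eq:sphere} is $\Sigma(A,p)*\Sigma(C,q)$. More generally, if $A_1,\dots,A_s$ partition $S$, the description of spines above shows that
\begin{equation}\label{eq:strata}
\bigl(\Sigma(A_1,p_1)*\dots*\Sigma(A_s,p_s)\bigr)_I\ \searrow\ \prod_{A_j\subseteq I}S^{p_j}.
\end{equation}

\begin{lemma}\label{lem:shared}
If disjoint simplices $\alpha$ and $\beta$ have a colour in common, then $\alpha*\partial\beta$ is a standard ball.
\end{lemma}

\begin{proof}
Since colours can be merged afterwards, we may assume that $a\in\alpha$ and $b\in\beta$ have the same colour and that all other colours are distinct. Let $J$ be a set of vertices other than $a,b$. If $J\neq\emptyset$, its stratum is the dual cell $J^*$. The stratum that also has the shared colour is $(Ja)^*\cup(Jb)^*$. Here $(Ja)^*$ is a ball, and $(Jb)^*$ is empty or a ball meeting it in the facet $(Jab)^*$.

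In the boundary $\partial\alpha*\partial\beta$, the set $J$ is still a simplex. At least one of $Ja$ and $Jb$ is a simplex unless $J$ contains all the other vertices, and if both are, then so is $Jab$. Hence all the required sets are balls.
\end{proof}

\begin{lemma}\label{lem:dual}
Order the colours and put $U_i=\bigcup_{j\le i}X_j$. Let $K$ be a triangulation of $W$ in which the strata of $X$ are subcomplexes and the $U_i$ are full. Give each vertex the least colour it has in $X$. Then an ambient isotopy carries $X$ to $X(K)$. Its restriction to $\partial W$ can be chosen to depend only on $\partial K$ and the filling of $\partial W$.
\end{lemma}

\begin{proof}
The union of the first $i$ pieces of $X(K)$ is the derived neighbourhood $\nu(U_i)$. Let $W^i$ be the closure of $W\setminus\nu(U_{i-1})$. Write a simplex of $K$ as $\sigma'*\sigma''$, where $\sigma'$ carries the colours less than $i$ and $\sigma''$ the others. By \eqref{eq:join} it meets $W^i$ in $c\sigma'\times\sigma''$. In this product, $X_i\cap W^i$ is $c\sigma'\times\sigma''_i$ and $X(K)_i$ is $c\sigma'\times\nu(\sigma''_i)$. So $X(K)_i$ is a regular neighbourhood of $X_i\cap W^i$ in $W^i$, and is obtained from it by adding a collar.

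For $i=1,2,\dots$ in turn, push across this collar, and extend the isotopy over $\nu(U_{i-1})$ using a collar on its frontier. All collars can be chosen first in $\partial W$.
\end{proof}

Call a simplex \emph{heavy} if all its vertices have the same colour $i$ and its dimension exceeds $d_i$. The next lemma is a variant of \cite[Theorem 3.1]{IKN}.

\begin{lemma}\label{lem:heavy}
Let $(K,L)$ be a coloured simplicial pair and $\emptyset\ne R\subseteq S$. Suppose that each simplex outside $L$ has at most $\sum_{i\in R}(d_i+1)$ vertices. By starring simplices outside $L$, with new vertices coloured in $R$, one can remove all heavy simplices outside $L$ whose colour is in $R$.
\end{lemma}

\begin{proof}
We induct on $|R|$. If $|R|=1$ there are no such simplices. Otherwise let $\sigma$ be a maximal one, of colour $i$. Its link $\Lambda$ has no vertex of colour $i$. Star $\sigma$ at a vertex $w$ with colour in $R\setminus i$. Since $|\sigma|\ge d_i+2$, the induction hypothesis applies to $(w*\Lambda,\Lambda)$ and $R\setminus i$, and gives a subdivision $T$ of $w*\Lambda$.

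Together these starrings replace $\sigma*\Lambda$ by $\partial\sigma*T$. Every new monochromatic simplex lies in $T\setminus\Lambda$ and is not heavy. So the number of simplices to be removed has dropped by one.
\end{proof}

\subsection{Trading along a stratum}\label{sec:trade}

Let $I$ be proper with $|I|\ge2$, and fix $o\in I$. Put $S/I=(S\setminus I)\cup\{o\}$. Letting $o$ stand for all of $I$ turns $d$ into a profile $d/I$ on $S/I$ with the same $m$. It is exact if $d$ is.

Let $\Delta$ be a simplex with one vertex of each colour in $I$, and let $\Delta^+=\Delta\cup(\partial\Delta\times[0,1])$. Given a filling $Y$ of a manifold $V$ with colours $S/I$, define a filling $Y^I$ of $V\times\Delta^+$ with colours $S$ as follows. Colour $V\times\Delta$ by $Y$, and colour $V\times\partial\Delta\times[0,1]$ by the dual filling of $\partial\Delta$. The $I$--stratum of $Y^I$ is $Y_o\times\{z\}$, where $z\in\partial\Delta$ is the point with colour set $I\setminus o$. If $B$ is a filled ball, then $cB\cong B\times[0,1]$ relative to $B$, so \eqref{eq:join} gives
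\begin{equation}\label{eq:BI}
B^I\cong B*\partial\Delta
\end{equation}
by a homeomorphism that does not depend on the filling of $B$.

Now let $X$ be a filling of $W$. The manifold $N=\bigcup_{j\notin I}X_{I\cup j}$ is filled by the colours $S\setminus I$. Let $V=X_I\cup(N\times[0,1])$, with the collar attached externally. The \emph{trivial filling} $Y^0$ of $V$ gives $X_I$ the colour $o$ and colours the collar by $N$. A \emph{tube} is an embedding $V\times\Delta^+\to W$ which sends $(x,z)$ to $x$ for $x\in X_I$, pulls $X$ back to $(Y^0)^I$, and pulls $\partial W$ back to $(\partial_0X_I\cup(\partial N\times[0,1]))\times\Delta^+$.

\begin{lemma}\label{lem:tube}
Tubes exist, and every tube in $\partial W$ extends to a tube in $W$. Any two tubes are related by an ambient isotopy preserving $X$.
\end{lemma}

\begin{proof}
For non-empty $J\subseteq I$, let $E_J\subset E^I$ be the cone of points having all colours in $J$. By downward induction on $J$, we identify a neighbourhood of $X_I$ in $X_J$ with a neighbourhood of $X_I\times0$ in $X_I\times E_J$. The identification is already given on $X_I\times\partial E_J$. Since $E_J\cong\partial E_J\times[0,\infty)$, extending it amounts to choosing a collar. One more collar, on the frontier of $\bigcup_{j\notin I}X_j$, gives an embedding of $V\times\Delta^+$ in which $X_I\times\Delta^+$ is coloured by a standard filling of $\Delta^+$, and $N\times[0,1]\times\Delta^+$ is coloured by $N$. For such embeddings the assertions follow, one collar at a time, from the existence and uniqueness of collars.

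It remains to identify this model with $(Y^0)^I$. Use the standard filling of $\Delta^+$ in which $\Delta$ has colour $o$ and the rest is coloured by $\partial\Delta$. Then the two models agree over $X_I$. Choose a collar $N\times[-1,0]\subset X_I$. Over $N\times[-1,1]$, each model is described by a filling of the ball $[-1,1]\times\Delta^+$ with colours $I\cup\{*\}$, where $*$ marks the points coloured by $N$. Both fillings of this ball are standard; for $(Y^0)^I$ use \eqref{eq:BI} and Lemma~\ref{lem:shared}. Coning gives a homeomorphism between them that fixes $\{-1\}\times\Delta^+$ and $[-1,0]\times\{z\}$. Take its product with the identity of $N$.
\end{proof}

Suppose that $Y$ is a filling of $V$ which agrees with $Y^0$ on $\partial V$. The \emph{trade} $X[Y]$ is obtained by replacing $(Y^0)^I$ with $Y^I$ in a tube. It agrees with $X$ on $\partial W$, and $X[Y^0]=X$. By Lemma~\ref{lem:tube}, its isotopy class does not depend on the tube. An isotopy of $Y$ gives an isotopy of $X[Y]$, by damping it along $\partial\Delta\times[0,1]$.

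\subsection{Compact manifolds have good fillings}

\begin{proposition}\label{pro:exist}
Let $d$ be a profile and $W$ a compact $n$--manifold. Every filling of $\partial W$ extends to a good filling of $W$.
\end{proposition}

\begin{proof}
We induct on $k$. By Lemma~\ref{lem:dual}, we may assume that the given filling is dual to $\partial K$, for a coloured triangulation $K$ of $W$. By \eqref{eq:P} we have $\sum_i(d_i+1)\ge n+1$. So Lemma~\ref{lem:heavy} removes all heavy simplices outside $\partial K$. Each piece of $X=X(K)$ collapses to $\partial_0X_i\cup K_i$ and is therefore good. This settles the case $k=2$.

Let $k\ge3$ and $I=\{o,b\}$. By induction there is a filling $Y$ of $V$ that is good for $d/I$ and agrees with $Y^0$ on $\partial V$. The strata $X[Y]_L$ with $L\supseteq I$ are copies of the corresponding strata of $Y$, so the proper ones are good.

Suppose $L\not\supseteq I$. The piece of colour $b$ is unchanged, and that of colour $o$ changes only by a partial collar. Otherwise $J=L\setminus I$ is non-empty. Write $\Delta=[-1,1]$, with $o$ at $-1$. For $L=J$, $J\cup b$ and $J\cup o$, the stratum $X[Y]_L$ meets $V\times\Delta$ in
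\[
Y_J\times[-1,1],\qquad Y_J\times\{1\},\qquad (Y_J\times\{-1\})\cup(Y_{J\cup o}\times[-1,1])
\]
respectively. The last product is an external collar. When $Y=Y^0$, the stratum $Y_J$ is itself a collar on $\partial_0Y_J$. So in each case $X[Y]_L$ is obtained from $X_L$ by attaching one handle for each handle of $Y_J$, of the same index. As $d_J\le d_L$, it is good if $X_L$ was.

Trading once along each pair of colours therefore makes all proper strata good.
\end{proof}

This proves Theorem~\ref{thm:general}(1) in the PL category. We also need the following observation from \cite{RT}.

\begin{lemma}\label{lem:connected}
Suppose that the proper strata of a filling of a closed, connected manifold have spines of codimension at least two. Then the centre is non-empty and connected.
\end{lemma}

\begin{proof}
Each component of a proper stratum has non-empty, connected boundary. Passing repeatedly to boundaries shows that it meets the centre. By induction on $k$, applied to its boundary, each component of a piece contains exactly one component of the centre. If two components of pieces meet, they therefore contain the same one. The claim follows since the manifold is connected.
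\end{proof}

\section{Uniqueness of multisections}\label{sec:uniqueness}

Throughout this section $d$ is exact. We formulate a relative statement (\S\ref{sec:flips}) and prove it for two colours (\S\ref{sec:two}), for the top-dimensional pieces (\S\ref{sec:top}), and then in general (\S\ref{sec:step}).

\subsection{Flips and stabilisations}\label{sec:flips}

Let $\alpha$ and $\beta$ be non-empty coloured simplices with $|\alpha|+|\beta|=n+2$. The \emph{flip} $(\alpha,\beta)$ replaces a ball in the interior of $W$ that is homeomorphic to the filled ball $\alpha*\partial\beta$ by $\partial\alpha*\beta$. A bistellar move at an interior simplex of a coloured triangulation gives a flip of the dual filling; we add an external collar to $W$ so that the ball is interior. By Lemma~\ref{lem:shared}, a flip is an isotopy if $\alpha$ and $\beta$ share a colour.

A \emph{family} is a set $\F$ of proper subsets of $S$ that contains the singletons and is closed under taking non-empty subsets. A filling is \emph{$\F$--good} if $X_I$ is good for all $I\in\F$. A simplex is \emph{$\F$--heavy} if its colour set $A$ lies in $\F$ and its excess exceeds $d_A$. A flip $(\alpha,\beta)$ is \emph{$\F$--admissible} if neither $\alpha$ nor $\beta$ is $\F$--heavy.

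Write $X\sim_\F X'$ if $X$ and $X'$ are related by isotopies, stabilisations, destabilisations and $\F$--admissible flips. The intermediate fillings are not required to be $\F$--good.

\begin{theorem}\label{thm:relative}
Let $\F$ be a family, and let $X$ and $X'$ be $\F$--good fillings of a compact $n$--manifold $W$ that agree on $\partial W$. Then $X\sim_\F X'$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}(2) in the PL category]
Let $\F$ consist of all proper subsets. If $\alpha$ and $\beta$ have disjoint colour sets $A$ and $C$, then
\[
e(\alpha)+e(\beta)=n+2-|A|-|C|\ge m+1>d_A+d_{S\setminus A}\ge d_A+d_C.
\]
So every $\F$--admissible flip is an isotopy. By Theorem~\ref{thm:relative}, two $d$--multisections are related by isotopies, stabilisations and destabilisations.

The centre is connected at the start by Lemma~\ref{lem:connected}, and these moves keep it connected. Two embeddings of $B(S,m)$ are then isotopic up to a reflection of the $m$--disc, by the disc theorem in the centre and the collar argument of Lemma~\ref{lem:tube}. The sphere \eqref{eq:sphere} has a symmetry reversing the orientation of its centre. Hence, up to isotopy, a stabilisation depends only on which sphere is used, and stabilisations commute. This gives a common stabilisation.
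\end{proof}

Below we use the following facts.
\begin{itemize}
\item[(W)] Given a finite triangulation and finitely many collapses between subpolyhedra, there is a stellar subdivision in which they are all simplicial. Simplicial collapses persist under starring. See \cite{W1} and \cite[Chapter II]{Hu}.
\item[(AI)] Every simplicial PL sphere has a stellar subdivision that is \emph{polytopal}, that is, isomorphic to the boundary of a simplicial polytope \cite{AI}.
\item[(BM)] A polytopal sphere has a shelling starting at any given facet \cite{BM}.
\end{itemize}
Joins, links and stellar subdivisions of polytopal spheres are polytopal.

\subsection{Two colours}\label{sec:two}

This case is a version of the classical Reidemeister--Singer argument.

\begin{proposition}\label{pro:two}
Theorem~\ref{thm:relative} holds for $k=2$.
\end{proposition}

\begin{proof}
Let $S=\{1,2\}$ and $p=d_1$, so $d_2=n-1-p$. Attach an external collar to $W$ and extend both fillings over it as products. For a polyhedron $L$ with $\partial_0X_1\subset L\subset W$, let $Z(L)$ be the filling of the enlarged manifold whose first piece is a regular neighbourhood of $L\cup(\partial_0X_1\times[0,1])$. We choose all these neighbourhoods to agree in the boundary. Collapses of $L$ relative to $\partial_0X_1$ change $Z(L)$ by isotopies. It suffices to compare $Z(X_1)$ with $Z(X_1')$.

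The piece $X_1$ collapses to $L_0=\partial_0X_1\cup P$ with $\dim P\le p$. Turning its handles upside down, we see that $X_2$ is built on $X_{12}$ by handles of index greater than $p$. So $W$ can be reduced to $L_0$ by collapses and removals of open discs of dimension greater than $p$. The same holds for $X'$.

Triangulate $W$ finely, with all stages of both reductions as subcomplexes. Each removal of a disc is the removal of one open simplex of the same dimension, followed by a collapse. Apply (W). A starred simplex with one open facet removed collapses simplicially to its boundary. We thus obtain a single triangulation $K$ in which both reductions consist of elementary simplicial collapses and removals of maximal simplices of dimension greater than $p$.

Run the reduction for $X$ backwards, from $L_0$ to $K$. At each stage $L$ consider $\bar L=\partial_0X_1\cup L^{(p)}$, where $L^{(p)}$ is the $p$--skeleton. Adding simplices of dimension greater than $p$ does not change $\bar L$. An expansion by $\tau\subset\sigma$ with $\dim\sigma\le p$ is an expansion of $\bar L$. If $\dim\sigma=p+1$, then only $\tau$ is added to $\bar L$. This attaches a $p$--handle to the first piece of $Z(\bar L)$. Its core is parallel into the old centre across a locally flat disc, namely the part of $\sigma$ outside the old piece. In a ball around this disc, the change is the connected sum with \eqref{eq:sphere}.

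Hence $Z(\partial_0X_1\cup K^{(p)})$ is a stabilisation of $Z(L_0)$, which is isotopic to $Z(X_1)$. By the same argument it is a stabilisation of $Z(X_1')$.
\end{proof}

\subsection{The top-dimensional pieces}\label{sec:top}

We first record how starring affects a sequence of flips. Let $\Omega$ be a simplicial complex containing triangulations $K^-$ and $K^+$ of $W$. Call $\Omega$ a \emph{stack} if its $(n+1)$--simplices can be listed as $F_r=\alpha_r*\beta_r$, $1\le r\le t$, so that
\begin{itemize}
\item $\Omega$ is built from $K^-$ by attaching $F_1,\dots,F_t$ along the $\alpha_r*\partial\beta_r$, and
\item $\Omega$ is built from $K^+$ by attaching $F_t,\dots,F_1$ along the $\partial\alpha_r*\beta_r$.
\end{itemize}
The flips $(\alpha_r,\beta_r)$ then lead from $K^-$ to $K^+$, through the complexes
\[
(K^-\cup F_1\cup\dots\cup F_r)\cap(K^+\cup F_{r+1}\cup\dots\cup F_t).
\]
Stacks are essentially the shellable pseudo-cobordisms of \cite{IKN}.

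Suppose $F=\alpha*\beta$ is attached along $\alpha*\partial\beta$, so that its new faces are those containing $\beta$. Star $\rho\subseteq F$ at $u$, and order the vertices of $\rho$ with those in $\beta$ first. Then $F$ is replaced by the simplices $F_x=u*(F\setminus x)$, $x\in\rho$, which we attach in this order. A face of $F_x$ is new if and only if it contains all $y\in\rho$ with $y<x$ and its carrier in $F$ contains $\beta$. This means that it contains
\begin{equation}\label{eq:star}
\beta_x=\begin{cases}\{u\}\cup(\beta\setminus\rho)\cup\{y<x\}&\text{if }x\in\beta,\\ \beta\cup\{y<x\}&\text{if }x\in\alpha.\end{cases}
\end{equation}
Thus starring preserves shellability. Interchanging $\alpha$ and $\beta$ and reversing the order replaces $\beta_x$ by its complement in $F_x$, so starring also preserves stacks. Each flip is replaced by a sequence of flips in the same ball. Hence the induced homeomorphism $|K^-|\to|K^+|$ changes only by an isotopy.

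\begin{proposition}\label{pro:top}
Theorem~\ref{thm:relative} holds if $k\ge3$ and $\F$ consists of the singletons.
\end{proposition}

\begin{proof}
Here $\F$--heavy means heavy. Exactness, applied to the partition into singletons, gives
\begin{equation}\label{eq:slack}
\sum_{i\in S}(d_i+1)\ge n+2.
\end{equation}

\emph{Step 1: a common triangulation.}
Triangulate $W$ so that $\partial W$, the strata of $X$ and $X'$, and the unions in Lemma~\ref{lem:dual} are full subcomplexes. Let $K$ be the first derived subdivision. The rule in Lemma~\ref{lem:dual} gives two colourings of $K$, and of any subdivision of $K$, and they agree on the boundary. By that lemma it suffices to compare their dual fillings. We arrange by starring that:
\begin{itemize}
\item[(a)] for both colourings, each $K_i$ collapses simplicially to the union of $K_i\cap\partial K$ and a complex of dimension at most $d_i$;
\item[(b)] the link of every interior simplex is polytopal.
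\end{itemize}

Before any starring, $G_i=|K_i|$ is $X_i$ with a collar on $X_i\cap U_{i-1}$ removed. So it collapses to the union of $G_i\cap\partial W$ and a polyhedron of dimension at most $d_i$. Use (W) to make these collapses simplicial for both colourings.

To obtain (a), we check that $K_i$ collapses simplicially to $(K_i\cap\partial K)\cup G_i$ after any sequence of starrings. When $\sigma$ is starred, the new vertex $w$ receives the largest colour $i$ of $\sigma$, and only $K_i$ changes. If $\sigma\in K_i$, then $K_i$ is starred, and (W) applies. Otherwise $K_i$ gains the cone $w*\sigma_i*(\lk\sigma)_i$. Pair the new simplices by adding or deleting a fixed vertex of $\sigma_i$. Paired simplices are either both interior or both in $\partial K$, and the interior pairs can be collapsed in order of decreasing dimension.

For (b), take a maximal interior simplex $\sigma$ whose link is not polytopal. By (AI), starring simplices that properly contain $\sigma$ makes its link polytopal. Starring a simplex $\rho$ with polytopal link creates no new non-polytopal links: the new vertex has link $\partial\rho*\lk\rho$, and old links change by starring. So this process ends with (b), and (b) persists under further starring of interior simplices.

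\emph{Step 2: removing heavy simplices.}
Fix one of the two colourings, and order the collapses in (a) by decreasing dimension. From now on we choose the colours of new vertices freely. Suppose that the next elementary collapse of $K_i$ removes $\tau$ and $v*\tau$, where $\dim\tau\ge d_i$. Then $\tau$ is interior, and $v$ is the only vertex of colour $i$ in the sphere $\Lambda=\lk\tau$.

Star $\tau$ at a vertex $w$ with colour in $R=S\setminus i$. A simplex of $w*\Lambda$ has at most $n+1-d_i$ vertices. By \eqref{eq:slack}, Lemma~\ref{lem:heavy} applies to $(w*\Lambda,\Lambda)$ and $R$. It gives a stellar subdivision $T$ of $w*\Lambda$ with no heavy simplex outside $\Lambda$. Altogether $\tau*\Lambda$ is replaced by $\partial\tau*T$. This performs the collapse in $K_i$. It adds to each other $K_j$ only simplices of dimension at most $d_j$, and these do not affect free faces of dimension at least $d_j$. After finitely many such replacements, no heavy interior simplex remains.

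We claim that each replacement is a composite of isotopies and admissible flips. By (b) and (BM), $w*\Lambda$ has a shelling whose first facet contains $v$. This property survives starring: in \eqref{eq:star} the first facet has $\beta=\emptyset$, so we may begin with a vertex $x\ne v$. Let $H_1,\dots,H_t$ be such a shelling of $T$. Write $H_r=\rho_r*\beta_r$, where $\rho_r$ is the minimal new face. Then $\beta_r$ is interior to the ball $T_r=H_1\cup\dots\cup H_r$.

Perform the flips $(\tau*\rho_r,\beta_r)$ for $r=t,\dots,1$. For $r>1$, the flip changes the link of $\tau$ from $\partial T_r$ to $\partial T_{r-1}$, and the last flip removes $\tau$. The result is $\partial\tau*T$. No $\beta_r$ is heavy, since none lies in $\Lambda$. For $r>1$, the face $\rho_r$ is not contained in $H_1$. So it has a vertex other than $v$, and $\tau*\rho_r$ is not monochromatic. For $r=1$ the flip is $(\tau,H_1)$, which is an isotopy because $v\in H_1$. This proves the claim.

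\emph{Step 3: changing the colouring.}
Return to the triangulation $K$ of Step 1. Let $K^-$ and $K^+$ be copies of it carrying the two colourings, glued along $\partial K$. Order the interior vertices. For each interior vertex $v$ add the simplices of $v^-*v^+*\lk v$, where an interior vertex of the link is taken from $K^+$ if it precedes $v$, and from $K^-$ otherwise.

The resulting complex $\Omega$ is a stack. Indeed, shell $\lk v$. A facet $H$ with minimal new face $\rho$ then gives the flip $(v^-*(H\setminus\rho),\,v^+*\rho)$. Here we use that the reverse of a shelling of a sphere is a shelling with the complementary minimal new faces. The flips belonging to $v$ take place in its star, so the induced homeomorphism of $W$ is isotopic to the identity relative to $\partial W$.

Carry out in $\Omega$ the starrings of Step 2 for both $K^-$ and $K^+$. By \eqref{eq:slack}, we may then apply Lemma~\ref{lem:heavy} to $(\Omega,K^-\cup K^+)$ with $R=S$. We obtain a stack with no heavy simplex outside $\partial K$. The simplices $\alpha_r$ and $\beta_r$ of a stack do not lie in $K^-\cap K^+=\partial K$, so all its flips are admissible. They join the two fillings produced by Step 2.
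\end{proof}

\subsection{The general case}\label{sec:step}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
We induct on $k$, and for fixed $k$ on the size of the family. By Propositions~\ref{pro:two} and~\ref{pro:top}, it suffices to pass from a family $\F$ to a family $\F^+=\F\cup\{I\}$, where $I\notin\F$. We use the notation of \S\ref{sec:trade}. The set
\[
\mathcal E=\{\{o\}\}\cup\{J\in\F: J\cap I=\emptyset\}
\]
is a family for $S/I$. Let $X$ be an arbitrary filling of $W$. By Proposition~\ref{pro:exist}, there is an $\mathcal E$--good filling $Y$ of $V$ that agrees with $Y^0$ on $\partial V$. Define $\Phi(X)$ to be the class of $X[Y]$ under $\sim_{\F^+}$. We will show:
\begin{itemize}
\item[(i)] $\Phi(X)$ does not depend on $Y$;
\item[(ii)] $\Phi$ is unchanged by stabilisations and $\F^+$--admissible flips;
\item[(iii)] $\Phi$ is unchanged by the remaining $\F$--admissible flips.
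\end{itemize}
This suffices. If $X$ and $X'$ are $\F^+$--good, then $X\sim_\F X'$ by induction, and so $\Phi(X)=\Phi(X')$. Their trivial fillings are $\mathcal E$--good, so $\Phi(X)$ and $\Phi(X')$ are the classes of $X$ and $X'$ themselves.

Flips with a shared colour are isotopies. So when a flip $(\alpha,\beta)$ is given below, we assume that $\alpha$ and $\beta$ have disjoint colour sets, called $A$ and $C$.

\smallskip
\emph{Proof of (i).}
Since $S/I$ has fewer colours, any two choices of $Y$ are $\sim_{\mathcal E}$--equivalent. By \eqref{eq:BI}, replacing a filled ball $B$ by $B'$ in $Y$ replaces $B*\partial\Delta$ by $B'*\partial\Delta$ in $X[Y]$.

Consider an $\mathcal E$--admissible flip $(\alpha,\beta)$, labelled so that $o\notin C$. Order the vertices of $\Delta$ with $o$ first. The passage from $\alpha*\partial\beta*\partial\Delta$ to $\partial\alpha*\beta*\partial\Delta$ is the sequence of flips
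\[
\bigl(\alpha*\{y>x\},\ \beta*\{y<x\}\bigr),
\]
where $x$ runs through the vertices of $\Delta$. There are two cases.

If $o\notin A$, these simplices have the same excesses as $\alpha$ and $\beta$, and colour sets containing $A$ and $C$ respectively. Families are closed under subsets and $d$ is monotone, so neither simplex is $\F^+$--heavy.

If $o\in A$, then all flips after the first have the shared colour $o$ and are isotopies. The first is $(\alpha*(\Delta\setminus o),\beta)$. The simplex $\beta$ is not $\F^+$--heavy. The other simplex has excess $e(\alpha)$ and colour set $A\cup I$. This set lies in $\F^+$ only if $A=\{o\}$, and then $e(\alpha)\le d_I$. So the first flip is $\F^+$--admissible.

Now consider a stabilisation of $Y$ by $\Sigma(A,p)*\Sigma(C,q)$, where $o\in A$. Lemma~\ref{lem:shared} gives
\[
B(S/I,m)*\partial\Delta\cong B(S,m),\qquad
\Sigma(A,p)*\partial\Delta=\partial\bigl(B(A,p+1)*\partial\Delta\bigr)\cong\Sigma(A\cup I,p).
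\]
So in $X[Y]$ a standard ball is replaced by the complement of a standard ball in $\Sigma(A\cup I,p)*\Sigma(C,q)$. This is a stabilisation.

\smallskip
\emph{Proof of (ii).}
Let $X$ and $X'$ differ by such a move in a ball $B$. We first note that $X_I\cap B$ and $X'_I\cap B$ have spines of dimension at most $d_I$. For a stabilisation this follows from \eqref{eq:strata}. For a flip, the $I$--stratum of $\alpha*\partial\beta$ is empty or collapsible, except that it may collapse to $S^{e(\beta)-1}$ when $C\subseteq I$. In that case $C\in\F^+$, so $e(\beta)\le d_C\le d_I$. The other side of the flip is symmetric.

Let $W^\circ$ be the closure of $W\setminus B$, and choose a tube $V^\circ\times\Delta^+$ in $W^\circ$. By Lemma~\ref{lem:tube}, it extends over $B$ to a tube for $X$, and also to a tube for $X'$. Choose an $\mathcal E$--good filling $Y^\circ$ of $V^\circ$ that is trivial on $\partial V^\circ$. Extend it by the trivial fillings over $B$, to obtain $Y$ and $Y'$.

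If $o\notin J$, then $Y_J$ is a collar with the handles of $Y^\circ_J$ attached. The piece $Y_o$ is obtained from $X_I\cap B$ and a collar on $\partial_0X_I$ by attaching the handles of $Y^\circ_o$. So $Y$ is $\mathcal E$--good, and likewise $Y'$. The fillings $X[Y]$ and $X'[Y']$ agree outside $B$ and differ inside $B$ by the original move. Hence $\Phi(X)=\Phi(X')$.

\smallskip
\emph{Proof of (iii).}
One of the two simplices has colour set $I$. Interchanging $X$ and $X'$ if necessary, we may assume that it is $\alpha$, and that $X$ contains $B=\alpha*\partial\beta$. We show that the flip is itself a trade.

Let $\bar\alpha$ be a simplex of dimension $e(\alpha)$ with all vertices of colour $o$. Lemma~\ref{lem:shared} gives $\alpha\cong\bar\alpha*\partial\Delta$. By \eqref{eq:BI}, there are homeomorphisms
\[
\alpha*\partial\beta\cong(\bar\alpha*\partial\beta)^I,\qquad \partial\alpha*\beta\cong(\partial\bar\alpha*\beta)^I
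\]
that agree on the boundary. By \eqref{eq:join}, $\bar\alpha*\partial\beta$ is the union of its piece of colour $o$ and the collar $c\bar\alpha\times\partial\beta$ on the frontier $\bar\alpha\times\partial\beta$. So it is a trivial filling, and we obtain a tube in $\partial B$. Extend this tube over $W^\circ$. Together with $B$, it forms a tube $V\times\Delta^+$ for $X$. In this tube $X'=X[Y^1]$, where $Y^1$ is obtained from $Y^0$ by the flip $(\bar\alpha,\beta)$.

If $o\notin J$, then $Y^1_J$ is a collar with $c\partial\bar\alpha\times X(\beta)_J$ attached along $c\partial\bar\alpha\times\partial_0X(\beta)_J$. This adds a handle only when $J=C$, and the handle has index $e(\beta)$. The flip is $\F$--admissible, so $Y^1_J$ is good for all $J\in\mathcal E$ other than $\{o\}$.

Let $V'\subset V$ be the union of $Y^1_o$ and a collar on its frontier. Then $V'\times\Delta^+$ is a tube for $X'$. Choose an $\mathcal E$--good filling $Y'$ of $V'$ that is trivial on $\partial V'$, and extend it by $Y^1$ to a filling $Y$ of $V$. We have $Y_o=Y'_o$. For $o\notin J$, the stratum $Y_J$ is a copy of $Y^1_J$ with the handles of $Y'_J$ attached. So $Y$ is $\mathcal E$--good, and $X[Y]=X'[Y']$ represents both $\Phi(X)$ and $\Phi(X')$.
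\end{proof}

\section{Counterexamples and smooth manifolds}

We first show that exactness is necessary, and then transfer all results to the smooth category.

\subsection{Profiles that are not exact}\label{sec:non}

Homology and cohomology have coefficients in $\mathbb Z/2$.

\begin{proposition}\label{pro:infinite}
Suppose that some profile $d'\le d$ gives equality in \eqref{eq:P} for a partition with $s\ge3$. Then every closed, connected $n$--manifold has infinitely many $d$--multisections, no two of which have a common stabilisation.
\end{proposition}

\begin{proof}
Put $p_j=d'_{A_j}$ and consider the sphere $Z=\Sigma(A_1,p_1)*\dots*\Sigma(A_s,p_s)$. Given a proper $I$, merge the parts contained in $I$ and apply \eqref{eq:P}. This shows that $\sum_{A_j\subseteq I}p_j\le d'_I$. By \eqref{eq:strata}, $Z$ is a $d$--multisection of $S^n$ with centre $\prod_jS^{p_j}$.

For a closed, connected $m$--manifold $F$, consider the trilinear form $\langle xyz,[F]\rangle$ on $\bigoplus_{0<j<m}H^j(F)$. The codimension of its radical is additive under connected sum. It is zero for $S^p\times S^q$ and positive for $\prod_jS^{p_j}$. Applied to the centre, it is therefore a stable invariant, and it distinguishes the connected sums of a given $d$--multisection with different numbers of copies of $Z$.
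\end{proof}

This applies to the profile of \cite{RT} for all $n\ge5$. For odd $n$, use the partition into singletons. For even $n$, lower $d_R$ by one for a single set $R$ with $k-2$ elements, and use the partition into $R$ and two singletons.

\begin{proof}[Proof of Theorem~\ref{thm:general}(3) in the PL category]
We may assume that Proposition~\ref{pro:infinite} does not apply. Call $A$ \emph{slack} if $d_A+d_{S\setminus A}>m$. Slack sets exist because $d$ is not exact. If $A$ is a minimal one and $\emptyset\ne J\subsetneq A$, then
\[
d_J=m-d_{S\setminus J}\le m-d_{S\setminus A}<d_A.
\]
Also $d_A\ge2$, and \eqref{eq:P} is strict for every partition containing $A$. So lowering $d_A$ by one gives a profile. Repeat this until only one complementary pair $A$, $S\setminus A$ is slack, with sum $m+1$. Lowering either member gives exact profiles $d',d''\le d$ with $d'_A\ne d''_A$.

Let $X$ be a $d'$--multisection of $T^n$. Let $U$ be the union of the pieces with colours in $A$, and $U'$ the union of the others. Put $a=d'_A+|A|-1$. By the Mayer--Vietoris spectral sequence, $U$ has no homology above degree $a$, and $U'$ has none above degree $n-1-a$. Hence $H_a(T^n,U)\cong H^{n-a}(U')=0$. So $a$ is the largest degree in which $H_*(U)\to H_*(T^n)$ is non-zero.

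A stabilisation changes $U$ by a boundary connected sum with a submanifold of a ball, and so preserves this degree. Thus a $d'$--multisection and a $d''$--multisection of $T^n$ have no common stabilisation.
\end{proof}

\subsection{Multisections of smooth manifolds}\label{sec:smooth}

Let $M$ be a closed smooth manifold. A smooth filling is defined by using smooth charts in Definition~\ref{def:filling}. A stratum is good if, after rounding corners, it has a smooth handle decomposition with indices at most $d_I$. For $m=2$ and $d\equiv1$, the good fillings are the smooth multisections of \cite{BCGM,CMRZ}; the local model is provided by \cite[Lemma 2.4]{BCGM}.

Fix a Whitehead triangulation $t\colon Q\to M$, which is a piecewise differentiable (PD) homeomorphism from a PL manifold. Apply Whitehead's theorem \cite{W2} to the strata of a smooth filling in order of increasing dimension. It shows that $t$ is PD isotopic to a triangulation which pulls the filling back to a PL filling of $Q$, and that the latter is unique up to isotopy. This operation respects connected sums. A smooth stratum is good if and only if its triangulation is, by the theory of smooth regular neighbourhoods \cite{Hi}.

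We use two results of smoothing theory, both valid in all dimensions; see \cite{BL}, \cite[Essay V]{KS} and \cite{Lu}.
\begin{itemize}
\item[(S1)] Let $O$ be a PL $r$--manifold without boundary. The simplicial set of families of compatible smoothings of $O$ is weakly equivalent to the space of lifts of its tangent microbundle from $BPL_r$ to $BO_r$. This is natural for open subsets and for products with $\R$, and it holds relative to germs along closed subsets.
\item[(S2)] $\pi_i(PL_{r+1}/O_{r+1},\,PL_r/O_r)=0$ for $i\le r+1$.
\end{itemize}

\begin{proposition}\label{pro:smooth}
Triangulation gives a bijection from smooth isotopy classes of smooth fillings of $M$ to isotopy classes of PL fillings of $Q$.
\end{proposition}

\begin{proof}
Given a filling, let $O_I$ be the set of points whose colour set is exactly $I$. A \emph{product system} consists of germs along $O_I\times0$ of colour-preserving embeddings of the $O_I\times E^I$, extending the inclusions. We require that, for $I\subset J$, the embedding for $I$ is given inside $O_J\times E^J$ by adding vectors of $E^I\subset E^J$. Product systems are constructed by induction on the dimension of the strata. In the smooth category one uses tubular neighbourhoods as in \cite[Lemma 2.4]{BCGM}. In the PL category one uses collars as in Lemma~\ref{lem:tube}, which also gives uniqueness up to isotopy preserving the filling.

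Fix a PL filling $X$ of $Q$ and a product system for it. Call a family of smoothings of $Q$ \emph{adapted} if near each $O_I$ it is the product of a family of smoothings of $O_I$ with $E^I$. In an adapted smoothing, $X$ is a smooth filling. We claim that for $j\le1$, a family of smoothings over $D^j$ that is adapted over $\partial D^j$ can be deformed, relative to $\partial D^j$, to an adapted family.

Treat the strata in order of increasing dimension. Suppose that the family is adapted along those preceding $O_I$, and let $r=\dim O_I$. By the compatibility condition, it is already a product along $O_I$ outside the interior of a compact submanifold $O'$. By (S1), the obstructions to making it a product along $O'$ as well lie in the groups
\[
H^i\bigl(O'\times D^j,\ \partial(O'\times D^j);\ \pi_i(PL_n/O_n,\,PL_r/O_r)\bigr).
\]
These vanish by (S2), since $\dim(O'\times D^j)\le r+1$. By the relative form of (S1), the deformation extends over $Q$ and can be kept fixed near the preceding strata. This proves the claim.

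A family of smoothings of the closed manifold $Q$ over a disc is a smooth fibre bundle, and is therefore trivial. So the case $j=0$ deforms $t$, by a PD isotopy, to a triangulation that carries $X$ to a smooth filling of $M$. This proves surjectivity.

For injectivity, let $Z^0$ and $Z^1$ be smooth fillings with isotopic triangulations. Choose smooth product systems for them, and triangulate each stratum by stratum, as a product near each $O_I$. After PL isotopies of $Q$, we have PD isotopic triangulations $t_0,t_1\colon Q\to M$ with $t_u(X)=Z^u$ for $u=0,1$, whose smoothings are adapted to the same product system. Apply the case $j=1$ to the resulting path of smoothings. Trivialise the bundle over the square, extending the given trivialisation on three sides. The fourth side gives a PD isotopy $t_u$ from $t_0$ to $t_1$ whose family of smoothings is adapted. The fillings $t_u(X)$ then form a smooth family, after reparametrising at the finitely many break points. Lift $\partial/\partial u$ to a vector field on $M\times[0,1]$ tangent to all strata. Its flow is a smooth isotopy from $Z^0$ to $Z^1$.
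\end{proof}

In particular, each sphere \eqref{eq:sphere} corresponds to a unique isotopy class of smooth fillings of the standard sphere, and a smooth stabilisation is a connected sum with one of these. The bijection in Proposition~\ref{pro:smooth} preserves goodness and stabilisation. So the smooth case of Theorem~\ref{thm:general} follows from the PL case. Taking $k=n-1$ and $d\equiv1$ completes the proof of Theorem~\ref{thm:main}.

\end{document}
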